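# The Madlener–Otto conjecture is false: groups presented by length-reducing rewriting systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Madlener and Otto conjectured in 1987 that every group presented by a finite convergent length-reducing rewriting system is plain. We show that PGL₂(ℤ) is a counterexample, using rules of the least possible length. We then characterise these groups up to a free factor. A finitely generated group G has a free product G ∗ F_r with such a presentation if and only if G is virtually free and its non-trivial torsion elements have finite centralisers. For inverse-closed systems we prove that plainness is decidable in polynomial time, and that isomorphism of plain groups is polynomial-time equivalent to isomorphism of finite groups.

## 1. Introduction

An *LR system* is a finite, confluent string rewriting system (Σ,T) in which every rule ℓ → r has |ℓ| > |r|. An *LR group* is a group presented, as a monoid, by an LR system. The system is *inverse-closed* if every letter has a letter as its inverse. Its *size* is |Σ| plus the total length of both sides of all rules. We write λ for the empty word and F_r for the free group of rank r. A group is *plain* if it is a free product of finitely many finite groups and copies of ℤ.

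Every plain group is an LR group. Madlener and Otto [14] conjectured the converse. The conjecture is recorded as open in 2026 in [13, Open Problem 41] and in [4].

### Previous results

- LR groups are virtually free (Diekert [6]), and their elements of infinite order have infinite cyclic centralisers (Madlener–Otto [15, Corollary 2.4]).
- The conjecture holds if all left-hand sides have length at most 2 (Avenhaus–Madlener–Otto [2]), and more generally if all right-hand sides have length at most 1 (Eisenberg–Piggott [8]).
- It holds for inverse-closed systems whose left-hand sides have length at most 3 (Elder–Piggott [9]).
- For inverse-closed systems, Elder and Piggott [10] characterised the Cayley graphs geometrically. They reduced plainness to a condition on a ball whose cardinality may be exponential in the size of the system. They deduced that non-plainness is in NP and that isomorphism of plain groups is in PSPACE.
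- Dietrich, Elder, Piggott, Qiao and Weiß [7] improved the last bound to Σ₃ᴾ.
- Carvalho [4] found a Cayley graph of the non-plain group S₃ ∗_{C₂} C₄ in which only one element has two geodesics, and asked whether this group is an LR group.

### New results

**Theorem 1.** *Let B be a finite group with |B| > 2, and let c ∈ B be an involution. On the alphabet {[x] : x ∈ B}, the rules*

$$[1][1]\to\lambda,\qquad [x][1][y]\to[xy],\qquad [x][c][y]\to[xc][cy]\qquad(x,y\in B)$$

*form an LR system. It presents the amalgam S₃ ∗_{⟨c⟩} B, which is not plain. In particular, PGL₂(ℤ) is presented by an LR system with 4 letters and 33 rules, and the Madlener–Otto conjecture is false.*

The left-hand sides have length at most 3 and the right-hand sides have length at most 2. So the theorems of [2] and [8] are best possible, and inverse-closure cannot be dropped from [9]. The case B = C₄ answers Carvalho's question.

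The next theorem replaces the conjecture, up to a free factor.

**Theorem 2.** *For a finitely generated group G the following are equivalent.*

1. *G embeds in an LR group.*
2. *G is virtually free, and every non-trivial element of finite order has finite centraliser.*
3. *G ∗ F_r is an LR group for all sufficiently large r.*

The third theorem strengthens the results of [10] and [7] in their own setting.

**Theorem 3.** *Let G be given by an inverse-closed LR system of size n.*

1. *Let K ⊆ G be the set of elements represented by prefixes of left-hand sides. Every finite subgroup of G is conjugate into KK⁻¹, and so has order at most n².*
2. *One can decide in deterministic polynomial time whether G is plain. If it is, one can compute in polynomial time an integer r and multiplication tables of non-trivial finite groups H₁, …, H_m with G ≅ H₁ ∗ ⋯ ∗ H_m ∗ F_r.*
3. *Isomorphism of plain groups given in this way is polynomial-time Turing equivalent to isomorphism of finite groups given by multiplication tables. It lies in NP and is decidable in time n^{O(log n)}.*

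We do not settle whether every group with an inverse-closed LR system is plain, nor whether r = 0 is always possible in Theorem 2.

### Results used

We use the critical pair criterion [3]: a terminating system is confluent if, whenever a word is covered by two overlapping or nested left-hand sides, its two rewritings have a common descendant. We also use three facts.

**(F1)** An LR group is virtually free, and its non-trivial torsion elements have finite centralisers.

This follows from [6] and [15], as observed in [10]. An infinite centraliser of such an element g would contain an element t of infinite order, and then g would lie in C(t) ≅ ℤ.

**(F2)** A finitely generated virtually free group acts on a locally finite tree with finite vertex stabilisers and finitely many orbits of vertices [12].

**(F3)** A group with an inverse-closed LR system is plain if and only if each non-trivial torsion element lies in a unique maximal finite subgroup [10, Theorem B].

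## 2. Proof of Theorem 1

**Confluence.** The table lists every non-trivial overlap of two left-hand sides, with a word to which both rewritings reduce. Here x, y, z ∈ B and m ∈ {1,c}.

| Overlap | Common descendant |
|---|---|
| `[1][1][x]` or `[x][1][1]` | `[x]` |
| `[1][1][m][x]` | `[m][x]` |
| `[x][m][1][1]` | `[x][m]` |
| `[x][1][1][y]` | `[x][y]` |
| `[x][1][c][y]` | `[xc][y]` |
| `[x][c][1][y]` | `[x][cy]` |
| `[x][c][c][y]` | `[xcy]` |
| `[x][1][y][1][z]` | `[xyz]` |
| `[x][1][y][c][z]` | `[xyc][cz]` |
| `[x][c][y][1][z]` | `[xc][cyz]` |
| `[x][c][y][c][z]` | `[xc][cyc][cz]` |

Each entry takes at most two steps on either side and uses only c² = 1. For example, the two rewritings of [x][c][c][y] are [xc][1][y] and [x][1][cy], and both rewrite to [xcy]. So the system is confluent.

**The group.** Let M be the monoid presented, and let

$$G_B=\langle a,B\mid a^2=1,\ aca=cac\rangle=S_3*_{\langle c\rangle}B .$$

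In G_B we have aa = 1, (ax)a(ay) = axy and (ax)(ac)(ay) = (axc)(acy). So [x] ↦ ax defines a homomorphism M → G_B.

Conversely, the first two kinds of rule show that [1] has square 1 in M and that φ(x) = [1][x] is a homomorphism B → M. In M we also have

$$[1]\,\varphi(c)\,[1]=[c][1]=[1][c][c]=\varphi(c)\,[1]\,\varphi(c).$$

So a ↦ [1], x ↦ φ(x) defines a homomorphism G_B → M. The two homomorphisms are mutually inverse on generators, so M ≅ G_B.

**Non-plainness.** A plain group acts on a tree, without inversions, with finite vertex stabilisers and trivial edge stabilisers. Every finite subgroup fixes a vertex, and a non-trivial element fixes at most one vertex. So two finite subgroups with non-trivial intersection generate a finite group. But S₃ and B share c and generate G_B, which is infinite because ⟨c⟩ is proper in both factors.

Finally, for B = C₂ × C₂ we obtain ⟨a,b,c | a², b², c², (ac)³, (bc)²⟩. This is the standard presentation of PGL₂(ℤ) [5, §7.2]. ∎

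*Remark.* The group G_B acts simply transitively on the oriented edges of a tree of triangles. The Cayley digraph above is the line digraph of that graph, in the sense of Harary and Norman [11].

## 3. From weighted digraphs to rewriting systems

Paths in digraphs are directed and may repeat vertices. Let X be a digraph with positive integer weights on its arcs. A *geodesic* is a path of least weight among those with the same initial and terminal vertices.

Call X a *good G-digraph* if:

- **(G1)** G acts on X preserving weights, freely on vertices, with finitely many orbits of vertices and arcs;
- **(G2)** there is exactly one geodesic from any vertex to any vertex;
- **(G3)** for some L, every non-geodesic path contains a non-geodesic subpath with at most L arcs.

Abraham, Elder, Piggott and Townsend [1] subdivide all edges of an undirected geodetic Cayley graph of G equally, and obtain one for G ∗ F_r. The next two lemmas are a directed analogue. In a digraph, different arcs may be subdivided by different amounts.

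**Lemma 4.** *If there is a good G-digraph, then there is one with all weights equal to 1.*

*Proof.* Replace each arc of weight w in X by a directed path of w unit arcs. The action on arcs of X is free, so (G1) persists.

For a vertex u interior to an old arc, let u⁻ and u⁺ be the tail and head of that arc. For an old vertex put u⁻ = u⁺ = u. Call a pair (u,v) *special* if u and v are interior to the same old arc and v is equal to or later than u.

A path from u to v that meets an old vertex consists of the forced path from u to u⁺, a path P of X from u⁺ to v⁻, and the forced path from v⁻ to v. If (u,v) is not special, every path has this form, and it is geodesic exactly when P is. If (u,v) is special, the direct path inside the arc is shorter than all the others. This proves (G2).

A non-geodesic path must meet an old vertex. If its part P is not geodesic, then P contains a non-geodesic subpath of bounded weight, by (G3) for X. If P is geodesic, then (u,v) is special, so P is the geodesic from the head of an arc to its tail. There are finitely many orbits of such geodesics, so the whole path has bounded length. This proves (G3). ∎

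**Lemma 5.** *If X is a good G-digraph with unit weights and m orbits of vertices, then G ∗ F_{m−1} is an LR group.*

*Proof.* Let Σ be the set of orbits of arcs, and label each arc by its orbit. Since the action is free, paths in the quotient digraph lift to X. Moreover, two non-empty paths in X have the same label exactly when they lie in the same orbit.

For each non-geodesic path U with at most L arcs, let U′ be the geodesic with the same endpoints. Include in T the rule label(U) → label(U′). Then T is finite and length-reducing.

Rewriting the label of a path gives the label of a path with the same endpoints. By (G3), a path with irreducible label is geodesic. So by (G2), every maximal sequence of rewritings of the label of a path ends at the same word. A word covered by two overlapping or nested left-hand sides labels a path in the quotient, and hence a path in X. Thus all critical pairs resolve, and T is confluent.

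If e is an arc and P is a path from its head to its tail, then the labels of eP and Pe reduce to λ. So the monoid presented is the group with presentation ⟨Σ | T⟩.

To identify this group, attach a disc to X along the loop U(U′)⁻¹ for each U as above. Call the resulting complex Y. In Y every directed path is homotopic, relative to its endpoints, to the geodesic. In particular directed loops are null-homotopic, so an arc traversed backwards is homotopic to a directed path. Hence Y is simply connected.

The group G permutes the cells of Y freely, so the quotient complex has fundamental group G. Identifying its m vertices gives a complex with fundamental group G ∗ F_{m−1}. That complex is the presentation complex of ⟨Σ | T⟩. ∎

## 4. Proof of Theorem 2

The implication (3) ⇒ (1) is trivial. The implication (1) ⇒ (2) follows from (F1), because both properties pass to subgroups.

Assume (2). Adding two letters t, t′ with rules tt′ → λ and t′t → λ adds a free factor ℤ to an LR group. So by Lemmas 4 and 5 it suffices to construct a good G-digraph.

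### 4.1. The construction

Let 𝒯 be a tree as in (F2), with metric d, and let V₀ be a set of representatives of its vertex orbits. A path in 𝒯 is *reduced* if it does not backtrack. Write [p,q] for the reduced path from p to q.

Suppose g ≠ 1 fixes a vertex, so that g has finite order. For p ∈ V₀, the set {x ∈ G : x⁻¹gx fixes p} is a finite union of cosets of the finite group C_G(g). Hence g fixes only finitely many vertices. Such elements g form finitely many conjugacy classes. So there is k ≥ 1 such that no non-trivial element fixes more than k vertices.

The digraph X has two kinds of vertices.

- A *window* is a reduced path σ = (p₀, …, p_k) in 𝒯. Put α(σ) = p₀, ω(σ) = p_k and |σ| = k.
- A *station* is a pair s = (g,p) ∈ G × V₀. We say that s lies *over* gp. Put α(s) = ω(s) = gp and |s| = 0. When concatenating paths in 𝒯, we treat s as the path of length zero at gp.

The group G acts freely on stations by left multiplication, and freely on windows by the choice of k. The set of stations over each vertex of 𝒯 is finite and non-empty. By freeness we can choose, equivariantly in σ, a station in(σ) over α(σ) and a station out(σ) over ω(σ).

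Each arc x → y has a *cost* d(ω(x),ω(y)) + ε(y), where ε(y) is 1 for a station and 0 for a window. It also has a *penalty*. Its weight is 10·cost + penalty. The arcs are as follows; the shifts are modelled on de Bruijn graphs.

| Arc | Present when | Penalty |
|---|---|---|
| shift (p₀,…,p_k) → (p₁,…,p_{k+1}) | (p₀,…,p_{k+1}) is reduced | 0 |
| entry s → σ | s lies over α(σ) | 0 if s = in(σ), otherwise 1 |
| exit σ → s | s lies over ω(σ) | 0 if s = out(σ), otherwise 2 |
| hop s → s′ | s ≠ s′ and d(ω(s),ω(s′)) < k | 0 |

All weights are positive. Since 𝒯 is locally finite with finitely many vertex orbits, (G1) holds.

### 4.2. Geodesics

A *leg* is a non-empty path in X with no station among its interior vertices. A leg from x to y is either a single hop, or a sequence of shifts (possibly empty) that may be preceded by an entry and followed by an exit. In the second case its windows sweep out a reduced path in 𝒯, of length at least k, that begins with x and ends with y.

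Put p = ω(x) and q = α(y). The description of legs gives the following.

- **(L1)** There is at most one leg from x to y, and none if x = y. It has cost d(p,ω(y)) + ε(y) and penalty at most 3.
- **(L2)** If x ≠ y and the concatenation x·[p,q]·y is reduced, then there is a leg from x to y.
- **(L3)** Conversely, if there is a leg from x to y, then x·[p,q]·y is reduced, unless x and y are windows that overlap in the swept path. In that exceptional case d(p,q) < k.

When p ≠ q, say that x is *blocked* if x·[p,q] is not reduced, and that y is *blocked* if [p,q]·y is not reduced. Only windows can be blocked.

**Lemma 6.** *For x ≠ y there is a unique geodesic from x to y. It is as follows.*

- **(a)** *If there is a leg from x to y, it is that leg.*
- **(b)** *If there is no leg and p = q, it is x → out(x) → y.*
- **(c)** *If there is no leg and p ≠ q, it has one interior station over p if x is blocked, one over q if y is blocked, and no others. These are its second and its penultimate vertex, respectively. Each equals out(its predecessor) if the predecessor is a window, and in(its successor) otherwise.*

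*Proof.* Put c₀ = d(p,q) + |y| + ε(y). Consider a path from x to y with interior stations s₁, …, s_j, where j ≥ 1, lying over t₁, …, t_j. Cut it into legs. By (L1) and (L3) its cost is

$$c_0+j+\delta,\qquad\text{where }\ \delta=d(p,t_1)+d(t_1,t_2)+\dots+d(t_j,q)-d(p,q).$$

Since 𝒯 is a tree, δ is a non-negative even integer.

In each case we find all paths of least cost. They will have at most three legs, and so penalty at most 9. The geodesics are therefore the paths of least penalty among those of least cost.

(a) The leg has cost at most c₀, and every other path has cost at least c₀ + 1.

(b) By (L2), both x and y are windows. The paths of least cost are x → s → y with s over p. The choice s = out(x) has penalty at most 1, and every other choice has penalty at least 2.

(c) Let b be the number of blocked endpoints. By (L2), b is 1 or 2. Choose any station over p if x is blocked, and any station over q if y is blocked. By (L1) and (L2) there is exactly one path having these as its interior stations, in this order. Its cost is c₀ + b.

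Every other path costs more. If δ > 0, then j + δ ≥ 3 > b. If δ = 0, all the t_i lie on [p,q]. By (L3) the path x·[p,t₁] is reduced, so t₁ = p if x is blocked. Similarly t_j = q if y is blocked. Hence j ≥ b, with equality only for the paths just constructed.

These paths differ only in their interior stations; their windows are the same. The total penalty is therefore a constant plus one independent term for each interior station s. This term is the sum of:

- 2, if the predecessor of s is a window σ and s ≠ out(σ);
- 1, if the successor of s is a window τ and s ≠ in(τ).

At least one neighbour of s on the path is a window. So the term has a unique minimum, at the stated station. ∎

The geodesic from a vertex to itself is the empty path, so (G2) holds.

### 4.3. Locality

To prove (G3), we show that a path P = v₀v₁⋯v_m with m ≥ 2k + 4 is geodesic whenever all its proper subpaths are.

By Lemma 6, an interior station of a geodesic is next to an endpoint. Applying this to the subpaths with four arcs shows that v₂, …, v_{m−2} are windows. If v₁ and v_{m−1} are also windows, then P is a leg and is geodesic. So assume that at least one of them is a station.

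Suppose v₁ is a station. Then v₀v₁v₂v₃ is a geodesic of type (c) whose initial vertex is blocked. So v₀ is a window, v₁ = out(v₀), and the first edge of v₂ reverses the last edge of v₀.

Suppose v_{m−1} is a station. Then v_{m−3}v_{m−2}v_{m−1}v_m is a geodesic of type (c) whose terminal vertex is blocked. So v_m is a window, v_{m−1} = out(v_{m−2}), and the first edge of v_m reverses the last edge of v_{m−2}.

Let ρ be the reduced path swept out by the maximal run of consecutive windows of P that contains v₂, …, v_{m−2}. Its length is at least k + m − 4 ≥ 3k. The vertex p = ω(v₀) lies on ρ at distance 0 or k from its start. The vertex q = α(v_m) lies on ρ at distance 0 or k from its end. Hence [p,q] is a subpath of ρ, with the same direction and of length at least k.

For the pair (v₀,v_m), it follows that v₀ is blocked exactly when v₁ is a station, and v_m is blocked exactly when v_{m−1} is a station. By (L3) there is no leg from v₀ to v_m. Thus P is precisely the geodesic described in Lemma 6(c).

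So X is a good G-digraph, and Theorem 2 follows. ∎

## 5. Proof of Theorem 3

Let (Σ,T) be an inverse-closed LR system of size n presenting G. The irreducible letters form a symmetric generating set Σ₀ of distinct non-trivial elements. Let Γ be the undirected Cayley graph for Σ₀, and now let d denote its metric. The geodesic words are exactly the irreducible words, so geodesics in Γ are unique.

The set K of elements represented by prefixes of left-hand sides contains 1, is connected in Γ, and has at most n elements. It also contains Σ₀: for a ∈ Σ₀, the word aa⁻¹ is reducible and its proper factors are not, so it is a left-hand side.

Put Q = KK⁻¹. Then Q = Q⁻¹ ⊇ K and |Q| ≤ n². Also, xK meets yK if and only if x⁻¹y ∈ Q.

### 5.1. Separation

For adjacent vertices x and y, the *branch* B(x,y) at x is the set of vertices whose geodesic from x begins with the edge xy.

**Lemma 7.** *Each component of Γ − xK lies in a single branch at x.*

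*Proof.* We may take x = 1. Let z and z′ = za be adjacent vertices in different branches, with geodesic words u and u′. It suffices to show that z ∈ K.

We have |u| = |u′|, since otherwise uniqueness of geodesics would make one word a prefix of the other. So ua is reducible. Write u = bv with b a letter. If va were reducible, then d(b,z′) ≤ |u′| − 1, and u′ would begin with b. So both u and va are irreducible. Hence ua is a left-hand side, and z ∈ K. ∎

**Lemma 8.** *Let A and A′ be disjoint non-empty connected sets of vertices of Γ. Let U be the component of Γ − A containing A′, and let U′ be the component of Γ − A′ containing A. Then U ∪ U′ = G.*

*Proof.* The complement of U is connected, contains A and misses A′. So it lies in U′. ∎

### 5.2. Finite subgroups

We prove part 1 by a weighted form of the classical centroid argument for trees.

Let H be a finite subgroup. Let μ be the probability measure on G with μ(v) proportional to $\sum_{h\in H}(2n)^{-d(h,v)}$. It is H-invariant and positive everywhere. A sphere of radius i has at most nⁱ vertices, so μ is well defined and

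$$\Phi(x)=\sum_{v\in G}\mu(v)\,d(x,v)$$

is finite. Since Φ(x) ≥ μ(1)·d(x,1), the function Φ attains its minimum at some x.

For each neighbour y of x,

$$0\le\Phi(y)-\Phi(x)\le 1-2\mu(B(x,y)).$$

By Lemma 7, each component of Γ − xK lies in some branch B(x,y). It omits y, because y ∈ xK. So it has measure strictly less than 1/2. By invariance, the same holds for the components of Γ − hxK for every h ∈ H.

Two such components cannot cover G. By Lemma 8, xK meets hxK, so x⁻¹hx ∈ Q. This proves part 1.

### 5.3. Finding all conjugators

For a non-trivial torsion element g, put

$$X_g=\{x\in G: x^{-1}gx\in Q\}=\{x\in G: xK\cap gxK\ne\emptyset\}.$$

By (F1) and part 1 we have |C_G(g)| ≤ n², so |X_g| ≤ n⁴.

**Lemma 9.** *Any x, y ∈ X_g are joined by a sequence x = x₀, …, x_j = y in X_g with x_i⁻¹x_{i+1} ∈ Q³ for all i.*

*Proof.* By induction on d(x,y), we may assume that no interior vertex of the geodesic from x to y lies in X_g. Let z be an interior vertex and put A = zK. Then A is disjoint from gA and from g⁻¹A.

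Let U and U⁻ be the components of Γ − A containing gA and g⁻¹A respectively. Lemma 8, applied to A and gA, gives U ∪ gU⁻ = G. If U ≠ U⁻, then gU is disjoint from gU⁻, so gU ⊆ U. This inclusion is proper, because gA lies in U and misses gU. That is impossible for an element of finite order. Hence U = U⁻ and

$$U\cup gU=G.$$

Now let w ∈ X_g, and suppose that wK misses A. There is a vertex v with both v and gv in wK. Since gv ∈ U ∪ gU, one of v and gv lies in U. As wK is connected, wK ⊆ U.

The vertices x and y lie in different branches at z, so by Lemma 7 they are not both in U. Therefore zK meets xK or yK. That is, z ∈ xQ ∪ yQ.

So the whole geodesic lies in xQ ∪ yQ. It starts in xQ and ends in yQ, so some vertex of xQ is equal or adjacent to a vertex of yQ. This gives x⁻¹y ∈ Q³. ∎

### 5.4. The algorithms

Store group elements as irreducible words. Products, inverses and equality can be computed in polynomial time. By part 1, we can also test in polynomial time whether two given elements generate a finite subgroup: enumerate the subgroup until it closes up or exceeds n² elements.

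Compute the set D of non-trivial torsion elements of Q. For g ∈ D we have 1 ∈ X_g. By Lemma 9, a breadth-first search inside X_g, starting at 1 and using steps in Q³, finds all of X_g. It visits at most n⁴ elements and tries at most n⁶ steps from each. All words involved have polynomial length.

Let M_g be the union of the finite subgroups containing g. By part 1, each of these subgroups lies in xQx⁻¹ for some x, and this x belongs to X_g. Therefore

$$M_g=\Bigl\{h\in\bigcup_{x\in X_g}xQx^{-1}:\ \langle g,h\rangle\text{ is finite}\Bigr\},$$

which can be computed in polynomial time.

**Plainness.** The element g lies in a unique maximal finite subgroup exactly when the finite set M_g is closed under multiplication. Every non-trivial torsion element is conjugate into D. So by (F3), G is plain if and only if M_g is closed under multiplication for every g ∈ D. This is a polynomial-time test.

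**The decomposition.** Suppose G is plain. Its non-trivial finite free factors represent the conjugacy classes of non-trivial maximal finite subgroups, each class once. Every such class contains some M_g with g ∈ D.

Form a graph on D by joining g to every element of D ∩ x⁻¹M_g x, for each x ∈ X_g. If g and g′ are joined, then M_g and M_{g′} are conjugate.

Conversely, suppose M_g and M_{g′} are conjugate. By part 1, choose x ∈ X_g with x⁻¹M_g x ⊆ Q. Then g′ = y⁻¹hy for some h ∈ D ∩ x⁻¹M_g x and some y ∈ G. Since g′ ∈ Q, we have y ∈ X_h. So g is joined to h, and h is joined to g′.

Choosing one g in each component of this graph therefore gives the finite factors M_g, with their multiplication tables. The rank r is the torsion-free rank of the abelianisation of G. It equals |Σ| minus the rank over ℚ of the exponent-sum matrix of the rules. This proves part 2.

**Isomorphism.** Two plain groups are isomorphic exactly when their ranks r agree and their finite factors can be matched by isomorphisms. So part 2 reduces the problem to polynomially many isomorphism tests of multiplication tables.

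A matching together with the isomorphisms is a certificate of polynomial size, so the problem is in NP. A group of order at most n² has a generating set of size at most 2·log₂ n, which can be found greedily. Trying all images of these generators gives the time bound n^{O(log n)}.

Conversely, a finite group H is presented by the inverse-closed LR system with letters [h] for h ∈ H and rules [1] → λ and [g][h] → [gh]. This gives the reverse reduction and proves part 3. ∎

## References

1. J. Abraham, M. Elder, A. Piggott, K. Townsend, *New constructions of free products and geodetic Cayley graphs*, arXiv:2509.22188.
2. J. Avenhaus, K. Madlener, F. Otto, *Groups presented by finite two-monadic Church–Rosser Thue systems*, Trans. Amer. Math. Soc. 297 (1986).
3. R. V. Book, F. Otto, *String-Rewriting Systems*, Springer, 1993.
4. A. Carvalho, *A non-plain virtually free group with a strictly 2-geodetic Cayley graph*, arXiv:2610.04491.
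5. H. S. M. Coxeter, W. O. J. Moser, *Generators and Relations for Discrete Groups*, 4th ed., Springer, 1980.
6. V. Diekert, *Some remarks on presentations by finite Church–Rosser Thue systems*, STACS 87, Lecture Notes in Comput. Sci. 247.
7. H. Dietrich, M. Elder, A. Piggott, Y. Qiao, A. Weiß, *The isomorphism problem for plain groups is in Σ₃ᴾ*, STACS 2022; arXiv:2110.00900.
8. A. Eisenberg, A. Piggott, *Gilman's conjecture*, J. Algebra 517 (2019); arXiv:1806.06155.
9. M. Elder, A. Piggott, *Rewriting systems, plain groups, and geodetic graphs*, Theoret. Comput. Sci. 903 (2022); arXiv:2009.02885.
10. M. Elder, A. Piggott, *On groups presented by inverse-closed finite convergent length-reducing rewriting systems*, arXiv:2106.03445.
11. F. Harary, R. Z. Norman, *Some properties of line digraphs*, Rend. Circ. Mat. Palermo 9 (1960), 161–168.
12. A. Karrass, A. Pietrowski, D. Solitar, *Finite and infinite cyclic extensions of free groups*, J. Austral. Math. Soc. 16 (1973).
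13. A. Kfoury, *String rewriting systems: brief introduction and sample of open problems*, arXiv:2608.19397.
14. K. Madlener, F. Otto, *Groups presented by certain classes of finite length-reducing string-rewriting systems*, Rewriting Techniques and Applications (Bordeaux, 1987), Lecture Notes in Comput. Sci. 256.
15. K. Madlener, F. Otto, *Commutativity in groups presented by finite Church–Rosser Thue systems*, RAIRO Inform. Théor. Appl. 22 (1988), 93–111.
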